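\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\wop}[1]{\langle#1\rangle}

\begin{document}

\title[Norm inflation for periodic generalized KdV equations]
{Norm inflation and growth of Sobolev norms for periodic generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

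\begin{abstract}
We show that the quartic Korteweg--de Vries equation on the circle exhibits norm
inflation in $H^s$ for $0<s<\frac13$. The exponent $\frac13$ is sharp: above it we prove
an a priori bound and the existence of solutions. For every even power $k\ge4$ and every
$s>1$, the same construction yields smooth solutions whose $H^s$-norm grows from
arbitrarily small to arbitrarily large values. Our resonances resemble those in the
Picard iterate used by Grube \cite{Gr} for the Zakharov system. We link many such
resonances into a cascade.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns real valued solutions of the generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\partial_t u+\partial_x^3u=\partial_x(u^k),\qquad u|_{t=0}=u_0\in H^s(\BT),
\end{equation}
on $\BT=\BR/2\pi\BZ$. The powers $k=2,3$ give the completely integrable KdV and modified
KdV equations. The quartic equation, $k=4$, is the first non-integrable one. For even $k$
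the sign of the nonlinearity can be changed by $u\mapsto-u$. Smooth solutions conserve
the mean, the $L^2$-norm and the energy $\int\frac12u_x^2+\frac1{k+1}u^{k+1}\di x$. The
scaling exponent is $s_c=\frac12-\frac2{k-1}$, which equals $-\frac16$ for $k=4$.

As in \cite{Ki,Gr}, \emph{norm inflation in $H^s$} means the following. For each
$\delta>0$, some smooth solution of \eqref{gkdv} on an interval $[0,T]$ satisfies
\begin{equation}\label{inflation}
\norm{u(0)}_{H^s}<\delta,\qquad \norm{u(T)}_{H^s}>\delta^{-1}
\end{equation}
and $T<\delta$. We address two questions. For which $s$ does norm inflation occur? And is
\eqref{inflation} possible above the energy space if $T$ is allowed to be large?

\subsection{Known well-posedness results.}
The low regularity theory goes back to Bourgain \cite{B93}. Staffilani \cite{St1} treated
general $k$ for $s\ge1$. Colliander, Keel, Staffilani, Takaoka and Tao
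\cite[Theorem 2]{CKSTT04} proved local well-posedness in $H^s(\BT)$ for $s\ge\frac12$,
which rules out norm inflation in that range. For $k=4$ these solutions are global by
work of Bao and Wu \cite{BW}. Chapouto and Kishimoto \cite{ChK} obtained local
well-posedness in Fourier--Lebesgue spaces.

Much more is known in the integrable cases. Kappeler and Topalov \cite{KT1,KT2} showed
that KdV is well-posed for $s\ge-1$ and defocusing modified KdV for $s\ge0$. Molinet
\cite{Mo} and Schippa \cite{Sc} constructed solutions of modified KdV below $H^{1/2}$
without using integrability. For $k\ge4$ we know of no a priori bound in $H^s(\BT)$ with
$0<s<\frac12$.

\subsection{Known ill-posedness and growth results.}
Below $H^{1/2}$ the quartic equation is not analytically well-posed \cite{CKSTT04}. A
statement of this kind says nothing about the size of solutions. For instance, the flow
of defocusing modified KdV is not uniformly continuous below $H^{1/2}$ \cite{CCT}, and
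yet it is continuous down to $L^2$. Norm inflation at negative regularity is known for
KdV, see Carles \cite{Ca} and the references there. We are not aware of a result on norm
inflation for \eqref{gkdv} with $s>\max\{0,s_c\}$.

For $s>1$, polynomial upper bounds in time were proved by Bourgain \cite{B96} and
Staffilani \cite{St1}. Whether higher Sobolev norms of solutions to non-integrable
Hamiltonian equations on tori really grow is one of the problems in \cite{B00}.
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT10} proved the analogue of
\eqref{inflation}, with large $T$, for the cubic Schr\"odinger equation on $\BT^2$.
Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} used a backward cascade to obtain
growth for $0<s<1$. On the circle, growth is known for models with no or weak
dispersion, such as the Szeg\H{o} equation \cite{GG} and a fractional quasilinear
Schr\"odinger equation \cite{MM}. To our knowledge the question was open for
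\eqref{gkdv} for every $k\ge4$.

\subsection{New results.}
We begin with short times.

\begin{theorem}[Norm inflation]\label{thm1}
Let $k\ge4$ be even. Equation \eqref{gkdv} exhibits norm inflation in $H^s(\BT)$ if
\[
-\frac2{k-1}<s<\frac1{k-1}\quad\text{and}\quad s\ne0.
\]
\end{theorem}

For the quartic equation the upper limit cannot be raised.

\begin{theorem}[A priori bound]\label{thm2}
Let $k=4$, $\frac13<s<\frac12$ and $R>0$. There is $T=T(s,R)>0$ such that every smooth
solution of \eqref{gkdv} with $\norm{u_0}_{H^s}\le R$ satisfies
\[
\sup_{0\le t\le T}\norm{u(t)}_{H^s}\le2\norm{u_0}_{H^s}.
\]
Moreover, for every real $u_0\in H^s(\BT)$ with $\norm{u_0}_{H^s}\le R$ there is a
distributional solution in $C([0,T];H^s)$ which obeys the same bound.
\end{theorem}

Over long times, every norm of positive order grows, apart from the one controlled by the
energy.

\begin{theorem}[Growth of Sobolev norms]\label{thm3}
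Let $k\ge4$ be even, $s>0$, $s\ne1$ and $\delta>0$. There are $T>0$ and a smooth
solution of \eqref{gkdv} on $[0,T]$ which satisfies \eqref{inflation}.
\end{theorem}

\begin{rem}
Let $k=4$, $s>-\frac23$ and $s\ne\frac13$. By Theorems \ref{thm1} and \ref{thm2},
conservation of the $L^2$-norm and \cite{CKSTT04}, norm inflation occurs if and only if
$s<\frac13$ and $s\ne0$. The threshold thus lies half a derivative above scaling.
Theorem \ref{thm1} also reaches above scaling for $k=6$. We do not treat the endpoint
$s=\frac13$ or odd $k$. Theorem \ref{thm2} makes no claim of uniqueness, and Theorem
\ref{thm3} does not provide a single unbounded orbit.
\end{rem}

A similar use of resonance appears in Grube \cite{Gr}, who builds on Bejenaru and Tao
\cite{BT}, Iwabuchi and Ogawa \cite{IO} and Kishimoto \cite{Ki}. There one places the data at
a few frequencies of size $N$, chosen so that the phase in the first nonlinear Picard
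iterate does not oscillate, and shows that this interaction determines the solution. For
\eqref{gkdv} and $s>0$, a single resonance changes the norm by a bounded factor only. We
therefore feed the output of each resonance into further ones.

The arrangement of frequencies in generations and families, and the use of product sets,
are taken from \cite{CKSTT10}. What is new is the way such a cascade is realized in one
dimension. The resonances form a cubic hypersurface. At a suitable real point of it two
frequencies coincide, and the dynamics reduce to a monotone system on a tree. We solve
that system and then move to nearby generic rational points.

Theorem \ref{thm2} combines a corrected energy as in \cite{CKSTT03}, frequency dependent
time intervals as in \cite{KoT,Mo,Sc}, and the decoupling theorem of Bourgain and
Demeter \cite{BD}.

\subsection{Outline}
Section \ref{sec2} fixes notation and derives the resonant system from the Picard
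iteration. In Section \ref{sec3} we choose the frequencies, construct a growing solution
of the resonant system and compare it with a true solution. This proves Theorems
\ref{thm1} and \ref{thm3}. Section \ref{sec4} contains the proof of Theorem \ref{thm2}.
Three auxiliary lemmas are collected in the appendix.

\section{Notation and preliminaries}\label{sec2}
We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. The
constant may depend on $k$, $s$ and a small parameter $\eps>0$. Functions on $\BT$ are
expanded as $u=\sum_n\hat u(n)e^{inx}$, and with $\wop n=(1+n^2)^{1/2}$ we put
\[
\norm u_{H^s}^2=\sum_n\wop n^{2s}\abs{\hat u(n)}^2,\qquad
\norm u_{\dot H^s}^2=\sum_{n\ne0}\abs n^{2s}\abs{\hat u(n)}^2.
\]
The Airy propagator $S(t)$ multiplies $\hat u(n)$ by $e^{itn^3}$. Fix a smooth even
function $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let
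$P_1$ have the symbol $\chi(n)$, and for $M=2,4,8,\dots$ let $P_M$ have the symbol
$\chi(n/M)-\chi(2n/M)$. We abbreviate $u_M=P_Mu$. The space $L^2_M$ consists of the
functions whose Fourier support lies in the support of the symbol of $P_M$.

We use the classical facts that smooth data have a unique maximal smooth solution, and
that it continues as long as its $H^2$-norm is bounded. For $k=4$ it is global, because
the conservation laws control the $H^1$-norm; see \cite{St1,CKSTT04}.

\subsection{Picard iteration and the resonant system}
The first nonlinear term in the Picard iteration for \eqref{gkdv} is
$\int_0^tS(t-t')\partial_x(S(t')u_0)^k\di t'$. Its $n$-th Fourier coefficient is
\[
in\,e^{itn^3}\sum_{n_1+\dots+n_k=n}\hat u_0(n_1)\cdots\hat u_0(n_k)\int_0^te^{it'\phi}\di t',
\qquad \phi:=n_1^3+\dots+n_k^3-n^3.
\]
Suppose that $u_0(x)=A\,v_0(Nx)$ for a fixed trigonometric polynomial $v_0$. The terms
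with $\phi\ne0$ are $O(A^kN^{-2})$, whereas those with $\phi=0$ have size $tNA^k$. For
$A=N^{-s}$ the latter become as large as the data at time $N^{(k-1)s-1}$. At that time
the higher iterates are no longer negligible. Keeping the resonant terms in all of them
amounts to solving the \emph{resonant system}
\begin{equation}\label{res}
\partial_\tau\hat v(n)=in\sum_{\substack{n_1+\dots+n_k=n\\ \phi=0}}\hat v(n_1)\cdots\hat v(n_k).
\end{equation}
This reduction is justified in Lemma \ref{lem:approx}.

\section{Norm inflation}\label{sec3}
In this section $k\ge4$ is even and $q:=k+1$. Let $I_-=\{1,2\}$ and
$I_+=\{3,\dots,q\}$, and set $\sigma_i=\pm1$ for $i\in I_\pm$. Resonances between two
incoming and $k-1$ outgoing waves are described by
\[
H=\Big\{y\in\BR^q:\sum_i\sigma_iy_i=0\Big\},\qquad
X=\Big\{y\in H\cap(0,\infty)^q:\sum_i\sigma_iy_i^3=0\Big\}.
\]
For $k=4$ an example is $(7,8,9,5,1)\in X$. The function
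$\theta^3+(2-\theta)^3/(k-2)^2$ is less than $2$ at $\theta=1$ and equals $8$ at
$\theta=2$. Fix $\theta\in(1,2)$ at which it equals $2$. Then
\begin{equation}\label{ystar}
y^*:=\Big(1,1,\theta,\frac{2-\theta}{k-2},\dots,\frac{2-\theta}{k-2}\Big)\in X.
\end{equation}
The function $\Phi(s):=\frac12\sum_{i\in I_+}(y_i^*)^{1+2s}$ is strictly convex and
$\Phi(0)=\Phi(1)=1$. Hence
\begin{equation}\label{Phi}
\Phi(s)<1\quad\text{for }0<s<1,\qquad\Phi(s)>1\quad\text{for }s\notin[0,1].
\end{equation}

Let $L\in\BN$. Our frequencies are labeled by words of length $L$. The $j$-th
\emph{generation} is $W_j=I_+^j\times I_-^{L-j}$, and $W=W_0\cup\dots\cup W_L$. Given
$y^1,\dots,y^L\in H$, we put
\[
n_w:=y^1_{w_1}\cdots y^L_{w_L},\qquad w\in\{1,\dots,q\}^L.
\]
A \emph{line} is a set of words $\{(w',i,w''):1\le i\le q\}$ in which one letter, say the
$j$-th, varies. It is called a \emph{family} if $w'\in I_+^{j-1}$ and
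$w''\in I_-^{L-j}$. A family consists of two parents in $W_{j-1}$ and $k-1$ children in
$W_j$. For a line $F$ we define $\sigma^F_w=\sigma_i$ if $w=(w',i,w'')\in F$, and
$\sigma_w^F=0$ if $w\notin F$. If $y^1,\dots,y^L\in X$, then by homogeneity
\begin{equation}\label{family}
\sum_w\sigma_w^Fn_w=\sum_w\sigma_w^Fn_w^3=0.
\end{equation}
We first show that generically the families account for all resonances, including those
which could excite a new frequency.

\begin{lemma}[Resonances]\label{lem:generic}
Every neighborhood of $y^*$ contains points $y^1,\dots,y^L\in X\cap\BQ^q$ such that the
numbers $n_w$, $w\in W$, are pairwise distinct and the following holds. Let
$c\in\BZ^W\setminus\{0\}$ be such that $\sum_w\abs{c_w}$ is even and at most $k$. If
\begin{equation}\label{closure}
\Big(\sum_wc_wn_w\Big)^3=\sum_wc_wn_w^3,
\end{equation}
then there is a family $F$ such that $c$ arises from $\sigma^F$ or $-\sigma^F$ by
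replacing one nonzero entry with zero.
\end{lemma}

\begin{proof}
Let $\psi:B\to\cU\subset X$ be the rational parametrization from Lemma \ref{lem:param}.
Through $\psi$, each of the finitely many equations \eqref{closure} and $n_w=n_{\tilde w}$
becomes the vanishing of a rational function on $B^L$. Those functions which are not
identically zero are all nonzero on an open dense set. This set contains rational points
arbitrarily close to the center. Since $\cU$ spans $H$, Lemma \ref{lem:tensor} shows that
$n_w-n_{\tilde w}$ is not identically zero on $\cU^L$ if $w\ne\tilde w$. It remains to
prove that $c$ has the stated form whenever \eqref{closure} holds on all of $\cU^L$.

Regard $\Lambda_c=\sum_wc_wn_w$ as a multilinear form on $H^L$. Fix $j$, and fix all
variables other than $y=y^j$ in $\cU$. Then $\Lambda_c$ is a linear form
$\ell(y)=\sum_i\ell_i\sigma_iy_i$, and the right-hand side of \eqref{closure} is a linear
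combination of the $y_i^3$. By Lemma \ref{lem:param} there are numbers $\nu_i$ with
$\ell(y)^3=\sum_i\nu_iy_i^3$ on all of $H$. Polarization gives
\[
\ell(h)\,\ell(h')\,\ell(h'')=\sum_i\nu_ih_ih_i'h_i'',\qquad h,h',h''\in H.
\]
We insert vectors of the form $\sigma_ae_a-\sigma_be_b\in H$, where $(e_i)$ is the
standard basis. On such a vector $\ell$ takes the value $\ell_a-\ell_b$. It follows that
any three pairs $\{a,b\}$ with $\ell_a\ne\ell_b$, not necessarily distinct, have a common
index. So the $\ell_i$ take at most two values, and if they take two, one of them is
taken only once. In other words, $\ell|_H$ is a multiple of a single coordinate $y_i$.

For each $i$, the remaining parameters for which $\ell|_H$ is a multiple of $y_i$ form
the common zero set of some analytic functions on $B^{L-1}$. These $q$ sets cover
$B^{L-1}$, so one of them is all of $B^{L-1}$. As $\cU$ spans $H$, the polynomial
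$\Lambda_c$ on $H^L$ is divisible by one coordinate of $y^j$. This is true for every $j$.
Therefore $\Lambda_c=\kappa\,n_{\bar w}$ for some $\kappa\in\BR$ and some
$\bar w\in\{1,\dots,q\}^L$.

The vector $\tilde c=c-\kappa\mathbf 1_{\{\bar w\}}$ has at most $q$ nonzero entries and
$\Lambda_{\tilde c}=0$. If $\tilde c=0$, then \eqref{closure} gives $\kappa^3=\kappa$.
Thus $\sum_w\abs{c_w}=1$, which is excluded. By Lemma \ref{lem:tensor}, $\tilde c$ is
therefore a nonzero multiple of $\sigma^F$ for a line $F$. Because $c$ is integral and
$\sum_w\abs{c_w}\le q-1$, the support of $c$ is $F\setminus\{\bar w\}$, where
$\bar w\in F$, and $c=\pm\sigma^F$ there. This support lies in $W$. It contains a word
$(w',i,w'')$ with $i\in I_-$, which forces $w''$ to have letters in $I_-$ only. It also
contains one with $i\in I_+$, which forces $w'$ to have letters in $I_+$ only. Hence $F$
is a family.
\end{proof}

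For arbitrary $y^1,\dots,y^L\in X$ we consider the following system for $x\in\BR^W$:
\begin{equation}\label{toy}
\dot x_w=\sum_{\text{families }F\ni w}\sigma_w^F\,\gamma_F\prod_{\tilde w\in F\setminus\{w\}}x_{\tilde w},
\qquad\gamma_F:=k!\prod_{\tilde w\in F}n_{\tilde w}^{1/2}.
\end{equation}

\begin{lemma}[Reduction]\label{lem:reduction}
Assume that the $n_w$, $w\in W$, are integers and have the properties in Lemma
\ref{lem:generic}. Let $x$ solve \eqref{toy} and let $\omega^{k-3}=i$. Then the real
trigonometric polynomial $v$ with
\[
\hat v(\pm n_w)=\omega^{\pm1}n_w^{1/2}x_w,\qquad w\in W,
\]
and no other Fourier coefficients solves \eqref{res}.
\end{lemma}

\begin{proof}
Consider a $k$-tuple of frequencies from $\{\pm n_w:w\in W\}$ with sum $n\ne0$ and
$\phi=0$. Let $c_w$ be the number of entries equal to $n_w$ minus the number of entries
equal to $-n_w$. Then $c\ne0$, the sum $\sum_w\abs{c_w}$ is even and at most $k$, and
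\eqref{closure} holds. By Lemma \ref{lem:generic} and \eqref{family}, $n=\pm n_w$ for some
$w\in W$. Moreover, the tuples with $n=n_w$ are exactly the $k!$ permutations of
$(-\sigma_w^F\sigma_{\tilde w}^Fn_{\tilde w})_{\tilde w\in F\setminus\{w\}}$ for the
families $F\ni w$. Since $\sum_i\sigma_i=k-3$, the right-hand side of \eqref{res} at
$n=n_w$ is
\[
\omega\,n_w^{1/2}\sum_{F\ni w}i\,\omega^{-(k-3)\sigma_w^F}\,\gamma_F
\prod_{\tilde w\in F\setminus\{w\}}x_{\tilde w}.
\]
We have $i\cdot i^{-\sigma}=\sigma$ for $\sigma=\pm1$, so this equals
$\omega n_w^{1/2}\dot x_w$. The equation at $-n_w$ is the complex conjugate. At all other
frequencies both sides of \eqref{res} vanish.
\end{proof}

We now study \eqref{toy} at the non-generic point $y^1=\dots=y^L=y^*$. There it is merely
an auxiliary system of ordinary differential equations. Since $y_1^*=y_2^*=1$, the number
$n_w$ for $w\in W_j$ depends only on the initial segment $b(w)\in I_+^j$ of $w$. Likewise,
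$\gamma_F=\gamma_b$ depends only on the segment $b$ shared by the two parents in $F$.

The segments $b$ of length $\abs b\le L$ form a tree with root $\emptyset$, in which $b$
has the children $bi$, $i\in I_+$. Put $\Pi_b=\prod_{i\in I_+}z_{bi}$ for $\abs b<L$, and
read $\gamma_b\Pi_b$ as $0$ for $\abs b=L$. Then $x_w=z_{b(w)}$ solves \eqref{toy}
provided that
\begin{equation}\label{tree}
\dot z_\emptyset=-\gamma_\emptyset\Pi_\emptyset z_\emptyset,\qquad
\dot z_{bi}=\gamma_bz_b^2\prod_{i'\in I_+\setminus\{i\}}z_{bi'}-\gamma_{bi}\Pi_{bi}z_{bi}.
\end{equation}

\begin{lemma}[Cascade on the tree]\label{lem:tree}
Let $L\ge1$, $\gamma_b>0$ and $0<\eta<1$. There are a positive solution of \eqref{tree}
and $\tau_*>0$ such that $z_\emptyset(0)=1$, $z_b(0)<\eta$ for $b\ne\emptyset$, and
\[
z_b(\tau_*)<\eta\quad\text{for }\abs b<L,\qquad
\abs{z_b(\tau_*)^2-1}\le L\eta^2\quad\text{for }\abs b=L.
\]
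\end{lemma}

\begin{proof}
Let $R_b$ be the sum of $z_{b'}^2$ over the path from the root to $b$, both ends included.
Its derivative telescopes:
\begin{equation}\label{Rb}
\dot R_b=-2\gamma_b\Pi_bz_b^2.
\end{equation}
In particular $R_b$ is constant for $\abs b=L$, so solutions are bounded and global. As
long as all components are positive we have $\dot z_b\ge-Cz_b$. Hence positive data give
positive solutions for $\tau\ge0$, and along them each $R_b$ is nonincreasing.

It suffices to find positive data as in the statement and a time $\tau_*$ with
\begin{equation}\label{goal}
R_b(\tau_*)<\eta^2\quad\text{for all }\abs b<L.
\end{equation}
Indeed, a leaf $bi$ then satisfies $z_{bi}(\tau_*)^2=R_{bi}(0)-R_b(\tau_*)$, where
$1\le R_{bi}(0)\le1+L\eta^2$.

We prove \eqref{goal} by induction on the depth. For depth $0$ there is nothing to show.
Take a solution for depth $L$ which satisfies \eqref{goal}. Extended by zero, it solves
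the system of depth $L+1$. We change the data at the new leaves to small positive numbers.
By continuous dependence \eqref{goal} still holds, and by monotonicity
$\lim_{\tau\to\infty}R_b<\eta^2$ for $\abs b<L$.

Now let $\abs b=L$. The components at the leaves are nondecreasing, so
$\Pi_b\ge\Pi_b(0)>0$. Then \eqref{Rb} gives $\int_0^\infty z_b^2\di\tau<\infty$. On the
other hand $z_b^2=R_b-R_{b^-}$ has a limit, where $b^-$ is the parent of $b$ and
$R_{b^-}:=0$ if $b=\emptyset$. This limit must be zero. Thus
$\lim R_b=\lim R_{b^-}<\eta^2$, and \eqref{goal} holds for depth $L+1$ at all sufficiently
large times.
\end{proof}

\begin{proposition}[Lower Sobolev bound]\label{prop:growth}
Let $s\in\BR\setminus\{0,1\}$ and $G>1$. There are $\tau_*>0$ and a real solution $v$ of
\eqref{res} on $[0,\tau_*]$, with Fourier support in a fixed finite subset of
$\BZ\setminus\{0\}$, such that
\[
\norm{v(\tau_*)}_{\dot H^s}>G\,\norm{v(0)}_{\dot H^s}>0.
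\]
\end{proposition}

\begin{proof}
Put $\mathcal N(x)=\sum_{w\in W}n_w^{1+2s}x_w^2$. At $y^1=\dots=y^L=y^*$ we have
\[
\mathcal N(\mathbf 1_{W_L})=\Phi(s)^L\,\mathcal N(\mathbf 1_{W_0}).
\]
Suppose first that $s\notin[0,1]$. By \eqref{Phi} we can fix $L$ with $\Phi(s)^L>G^2$.
Lemma \ref{lem:tree} provides solutions of \eqref{toy} which start arbitrarily close to
$\mathbf 1_{W_0}$ and end arbitrarily close to $\mathbf 1_{W_L}$. We fix one with
\begin{equation}\label{ratio}
\mathcal N(x(\tau_*))>G^2\mathcal N(x(0))>0.
\end{equation}
If $0<s<1$, we instead fix $L$ with $\Phi(s)^L<G^{-2}$ and replace $x(\tau)$ by
$-x(\tau_*-\tau)$. This is again a solution because $k$ is even, and it satisfies
\eqref{ratio}.

The coefficients of \eqref{toy} and of $\mathcal N$ depend continuously on
$y^1,\dots,y^L$, while the index set $W$ and the families do not change. We keep $x(0)$
and $\tau_*$ fixed. Then the solution exists on $[0,\tau_*]$ and satisfies \eqref{ratio}
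whenever all $y^j$ are close enough to $y^*$. We choose them by Lemma \ref{lem:generic}.

Finally, we multiply $y^1$ by a common denominator of the $n_w$. This preserves the
properties in Lemma \ref{lem:generic} and multiplies all $\gamma_F$ by the same factor.
After rescaling time, \eqref{ratio} still holds. Lemma \ref{lem:reduction} yields a
solution $v$ of \eqref{res} with $\norm v_{\dot H^s}^2=2\mathcal N(x)$.
\end{proof}

The passage to the full equation is a standard averaging argument, compare \cite{Sch}.
Resonant approximations were used to prove norm inflation in \cite{CK,Ca}.

\begin{lemma}[Existence and approximation]\label{lem:approx}
Let $v$ be as in Proposition \ref{prop:growth} and let $r\ge2$ be an integer. For all
large $\mu$, the smooth solution of
\begin{equation}\label{eqU}
\partial_\tau U+\mu\,\partial_x^3U=\partial_x(U^k),\qquad U(0)=v(0),
\end{equation}
exists on $[0,\tau_*]$ and satisfies
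$\norm{U(\tau)-S(\mu\tau)v(\tau)}_{H^r}\le C\mu^{-1}$ there. The constant $C$ is
independent of $\mu$.
\end{lemma}

\begin{proof}
Equation \eqref{eqU} is \eqref{gkdv} with amplitude and time rescaled, so the local theory
applies. Let $V=V_0+V_1$, where $V_0=S(\mu\tau)v$ and
\[
V_1=\sum_{\substack{n_1,\dots,n_k\\ \phi\ne0}}\frac n{\mu\phi}\,
\hat v(n_1)\cdots\hat v(n_k)\,e^{inx+i\mu\tau(n_1^3+\dots+n_k^3)},\qquad n=n_1+\dots+n_k.
\]
The sum is finite and real valued, and $V_1=O(\mu^{-1})$ in every Sobolev norm. Apply
$\partial_\tau+\mu\partial_x^3$. By \eqref{res}, $V_0$ produces the terms of
$\partial_x(V_0^k)$ with $\phi=0$. The function $V_1$ produces those with $\phi\ne0$, and
terms of size $\mu^{-1}$ in which $\partial_\tau$ falls on $\hat v$. Hence $V$ solves the
equation in \eqref{eqU} up to an error $\mathcal E$ with
$\norm{\mathcal E}_{H^r}\le C\mu^{-1}$.

The difference $Z=U-V$ satisfies $\norm{Z(0)}_{H^r}\le C\mu^{-1}$ and
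\[
\partial_\tau Z+\mu\partial_x^3Z=kU^{k-1}\partial_xZ+k(U^{k-1}-V^{k-1})\partial_xV-\mathcal E.
\]
We differentiate up to $r$ times and pair with the same derivative of $Z$. The dispersive
term drops out. In the term containing $\partial_x^{r+1}Z$ we integrate by parts. As $V$ is
bounded in $H^{r+1}$ uniformly in $\mu\ge1$, we obtain
\[
\frac{\mathrm d}{\mathrm d\tau}\sum_{j\le r}\norm{\partial_x^jZ}_{L^2}^2
\le C\norm Z_{H^r}^2+C\mu^{-2}
\]
as long as $\norm Z_{H^r}\le1$. For large $\mu$, Gronwall's inequality and the
continuation criterion show that $U$ exists on $[0,\tau_*]$ and that
$\norm Z_{H^r}\le C\mu^{-1}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}}
Let $s>-\frac2{k-1}$ with $s\notin\{0,1\}$, and let $0<\delta<1$. Fix $v$ and $\tau_*$ by
Proposition \ref{prop:growth} with $G=4\delta^{-2}$. For $N\in\BN$ set
\[
A=\frac{\delta N^{-s}}{2\norm{v(0)}_{\dot H^s}},\qquad
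\mu=\frac{N^2}{A^{k-1}},\qquad T=\frac{\tau_*}{NA^{k-1}}.
\]
The number $\mu$ is a constant multiple of $N^{2+(k-1)s}$ and tends to infinity with $N$.
For large $N$ let $U$ be given by Lemma \ref{lem:approx} with $r\ge\max\{2,s\}$. Then
\[
u(t,x)=A\,U(NA^{k-1}t,Nx)
\]
is a smooth solution of \eqref{gkdv} on $[0,T]$. Its mean is zero, so its Fourier support
lies in $N\BZ\setminus\{0\}$ and
\[
\norm{u(t)}_{H^s}=\big(1+O(N^{-2})\big)\,AN^s\,\norm{U(NA^{k-1}t)}_{\dot H^s}.
\]
Consequently, as $N\to\infty$,
\[
\norm{u(0)}_{H^s}\to\frac\delta2,\qquad
\norm{u(T)}_{H^s}\to\frac\delta2\,\frac{\norm{v(\tau_*)}_{\dot H^s}}{\norm{v(0)}_{\dot H^s}}>\frac2\delta.
\]
This gives \eqref{inflation} for large $N$ and proves Theorem \ref{thm3}. The time $T$ is
a constant multiple of $N^{(k-1)s-1}$. It tends to zero if $s<\frac1{k-1}$, which proves
Theorem \ref{thm1}.\qed

\section{Absence of norm inflation above \texorpdfstring{$s=\frac13$}{s=1/3}}\label{sec4}
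From now on $k=4$ and $\frac13<s<\frac12$. Let $u$ be a smooth solution on $[0,T]$ with
$T\le1$, and put
\[
\rho:=\sup_{0\le t\le T}\norm{u(t)}_{H^s}.
\]
Implicit constants do not depend on $u$ or $T$. The letters $M,K,N,N_i$ denote dyadic
numbers.

We use the planar case of the discrete restriction theorem of Bourgain and Demeter
\cite[Theorem 2.2]{BD}. It states that if $\Xi$ is an $M^{-1}$-separated subset of a fixed
compact $C^2$ arc with nonvanishing curvature, and $D\subset\BR^2$ is a disc of radius at
least $M^2$, then
\begin{equation}\label{BD}
\Big(\frac1{\abs D}\int_D\Big|\sum_{\xi\in\Xi}a_\xi e^{2\pi iz\cdot\xi}\Big|^6\di z\Big)^{1/6}
\lesssim M^\eps\norm a_{\ell^2}.
\end{equation}

\begin{lemma}[Short-time Strichartz estimate]\label{lem:str}
If $\varphi\in L^2_M$ and $J$ is an interval with $\abs J\le M^{-1}$, then
\[
\norm{S(t)\varphi}_{L^6(J\times\BT)}\lesssim M^{-\frac16+\eps}\norm\varphi_{L^2}.
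\]
\end{lemma}

\begin{proof}
The case $M=1$ is trivial. Otherwise we may assume that $\abs J=M^{-1}$ and, by splitting
and conjugation, that $\hat\varphi$ is supported in $[M/2,2M]$. Apply \eqref{BD} to the
points $(n/M,n^3/M^3)$ on the arc $\{(\xi,\xi^3):\frac12\le\xi\le2\}$, with
$2\pi z=(Mx,M^3t)$. The set where $x\in[0,2\pi M]$ and $t\in J$ fills a fixed proportion
of a disc of radius $M^2$. By periodicity, the mean of $\abs{S(t)\varphi}^6$ over this set
equals its mean over $J\times\BT$.
\end{proof}

Next we record two bounds for the nonlinearity. Given $M$, write $u=u_{\rm lo}+u_{\rm hi}$
with $u_{\rm hi}=\sum_{K>M/32}u_K$. Then $P_M(u_{\rm lo}^4)=0$, so
\[
P_M(u^4)=P_M\big(u_{\rm hi}(u^3+u^2u_{\rm lo}+uu_{\rm lo}^2+u_{\rm lo}^3)\big).
\]
The space $H^s$ embeds into $L^p$ for $\frac1p=\frac12-s$, and in particular into $L^6$.
Therefore, at each time,
\begin{align}
\norm{P_M(u^4)}_{L^{6/5}}&\lesssim\rho^3\sum_{K>M/32}\norm{u_K}_{L^3},\label{nl1}\\
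\norm{P_M(u^4)}_{L^2}&\lesssim M^{\frac32-3s}\rho^3\norm{u_{\rm hi}}_{L^2}
\lesssim M^{\frac32-4s}\rho^4.\label{nl2}
\end{align}
In \eqref{nl2} we used Bernstein's inequality from $L^r$ to $L^2$, where
$\frac1r=\frac3p+\frac12=2-3s\in(\frac12,1)$.

\begin{lemma}[Superposition of free waves]\label{lem:free}
For each interval $J\subset[0,T]$ with $\abs J\le M^{-1}$ there is $h\in L^1(\BR;L^2_M)$
such that
\begin{equation}\label{rep}
u_M(t)=\int_\BR e^{it\lambda}S(t)h(\lambda)\di\lambda\quad\text{for }t\in J
\end{equation}
and $\norm h_{L^1L^2}\lesssim M^{-s+\eps}(\rho+\rho^7)$.
\end{lemma}

\begin{proof}
Let $Y_M$ be the supremum over such $J$ of the infimum of $\norm h_{L^1L^2}$ over all
representations \eqref{rep}. With the supremum over the same intervals, put
\[
F_M=\sup_JM^{5/6}\norm{P_M(u^4)}_{L^{6/5}(J\times\BT)}.
\]
Let $J=[t_0,t_1]$. Extend $S(-t)u_M(t)$ continuously from $J$ to $\BR$ by constants,
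multiply by $\chi(M(t-t_0))$, and call the result $g$. Then
$h(\lambda)=\frac1{2\pi}\int e^{-it\lambda}g(t)\di t$ satisfies \eqref{rep}, once we know
that it is integrable. On $J$ we have $g'=S(-t)\partial_xP_M(u^4)$. Outside $J$, the
derivative $g'$ is $O(M^{1-s}\rho)$ in $L^2$ and is supported in a set of measure
$O(M^{-1})$. This gives
\[
\norm{h(\lambda)}_{L^2}\lesssim M^{-1-s}\rho,\qquad
\abs\lambda\,\norm{h(\lambda)}_{L^2}\lesssim M^{-s}\rho+M^{\eps/2}F_M,\qquad
\norm{\lambda h}_{L^2L^2}\lesssim M^{3/2}(\rho+\rho^4).
\]
The second bound uses the dual of Lemma \ref{lem:str}. The third uses Plancherel's theorem
and \eqref{nl2}. We apply the three bounds for $\abs\lambda\le M$, for
$M<\abs\lambda\le M^5$ and, with the Cauchy--Schwarz inequality, for $\abs\lambda>M^5$.
The result is
\begin{equation}\label{YM}
Y_M\lesssim M^\eps\big(M^{-s}(\rho+\rho^4)+F_M\big).
\end{equation}
Since $u$ is smooth, it follows that $Y:=\sup_MM^{s-3\eps}Y_M$ is finite.

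For $K>M/32$ we split $J$ into $O(K/M)$ intervals of length at most $K^{-1}$. Lemma
\ref{lem:str} and Minkowski's inequality yield
$\norm{u_K}_{L^6(J\times\BT)}\lesssim M^{-1/6}K^\eps Y_K$. We also have
$\norm{u_K}_{L^2(J\times\BT)}\lesssim M^{-1/2}K^{-s}\rho$. By interpolation,
\[
\norm{u_K}_{L^3(J\times\BT)}\lesssim M^{-1/3}K^{-s+2\eps}(\rho Y)^{1/2}.
\]
If $2\eps<s$, then \eqref{nl1} and H\"older's inequality in time give
$F_M\lesssim M^{-s+2\eps}\rho^{7/2}Y^{1/2}$. Inserting this into \eqref{YM}, we find
$Y\lesssim\rho+\rho^4+\rho^{7/2}Y^{1/2}$. Hence $Y\lesssim\rho+\rho^7$, and $\eps$ was
arbitrary.
\end{proof}

Let $\Gamma=\{n\in\BZ^5:n_1+\dots+n_5=0\}$ and $\Omega(n)=n_1^3+\dots+n_5^3$. The next
estimate requires no smoothness of the multiplier.

\begin{lemma}[Quintilinear bound]\label{lem:five}
Let $N=N_1\ge\dots\ge N_5$. For every bounded function $m$ on $\Gamma$ and $t\in[0,T]$,
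\[
\Big|\int_0^t\sum_{n\in\Gamma}m(n)\prod_{i=1}^5\widehat{u_{N_i}}(t',n_i)\di t'\Big|
\lesssim\norm m_{\ell^\infty}N^{\frac56+\eps}(\rho+\rho^7)^5\prod_{i=1}^5N_i^{-\frac16-s}.
\]
\end{lemma}

\begin{proof}
Let $\varphi_i\in L^2_{N_i}$, and let $\varphi_i^+$ have the Fourier coefficients
$\abs{\hat\varphi_i}$. The Fourier transform of $\vartheta(t)=\max\{1-\abs t,0\}$ is
nonnegative and bounded below on $[-1,1]$. So, uniformly in $\lambda\in\BR$,
\begin{align*}
\sum_{\substack{n\in\Gamma\\ \abs{\Omega+\lambda}\le N}}\prod_i\abs{\hat\varphi_i(n_i)}
&\lesssim N\,\Big|\int_\BR\int_\BT\vartheta(Nt)e^{it\lambda}\prod_iS(t)\varphi_i^+\di x\di t\Big|
\lesssim N^{\frac56+\eps}\prod_iN_i^{-\frac16}\norm{\varphi_i}_{L^2}.
\end{align*}
In the last step we placed all six factors in $L^6$ and used Lemma \ref{lem:str}.

If $\abs J\le N^{-1}$, then
$\abs{\int_Je^{it(\Omega+\lambda)}\di t}\lesssim(N+\abs{\Omega+\lambda})^{-1}$. The values
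of $\Omega+\lambda$ which occur lie in $O(N^2)$ consecutive intervals of length $N$.
Summing over these costs a logarithm, so
\[
\Big|\int_J\sum_{n\in\Gamma}m(n)e^{it(\Omega+\lambda)}\prod_i\hat\varphi_i(n_i)\di t\Big|
\lesssim\norm m_{\ell^\infty}N^{-\frac16+2\eps}\prod_iN_i^{-\frac16}\norm{\varphi_i}_{L^2}.
\]
Now split $[0,t]$ into at most $N$ such intervals $J$. On each of them represent $u_{N_i}$
by a function $h_i$ as in Lemma \ref{lem:free}. Apply the last bound with
$\varphi_i=h_i(\lambda_i)$ and $\lambda=\sum_i\lambda_i$, integrate in the $\lambda_i$, and
rename $\eps$.
\end{proof}

We measure the high frequency part of the solution by
\[
E_K(u)=\sum_na_K(n)\abs{\hat u(n)}^2,\qquad a_K(\xi)=\big(1-\chi(\xi/K)\big)\wop\xi^{2s}.
\]

\begin{proposition}[Sobolev bound]\label{prop:energy}
Let $\kappa=\frac12(3s-1)$. For all $K\ge1$ and $t\in[0,T]$,
\[
\abs{E_K(u(t))-E_K(u_0)}\lesssim K^{-\kappa}(\rho^5+\rho^{35}).
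\]
\end{proposition}

\begin{proof}
Put $f(\xi)=\xi a_K(\xi)$ and $m(n)=f(n_1)+\dots+f(n_5)$. The equation and symmetrization
give
\[
\frac{\mathrm d}{\mathrm dt}E_K(u)=-\frac{2i}5\sum_{n\in\Gamma}m(n)\prod_{j=1}^5\hat u(n_j).
\]
Let $n_1^*\ge\dots\ge n_5^*$ be the decreasing rearrangement of
$\abs{n_1},\dots,\abs{n_5}$. Note that $m(n)=0$ unless $n_1^*>K$. Lemma \ref{lem:symbol}
applies uniformly in $K$ and yields
\[
\abs m\le C_0\wop{n_1^*}^{2s-2}\abs\Omega+C_0\wop{n_4^*}^{2s}n_5^*.
\]
Let $\Gamma_1\subset\Gamma$ be the set where $\Omega\ne0$ and
$\abs m\le2C_0\wop{n_1^*}^{2s-2}\abs\Omega$. On $\Gamma_2=\Gamma\setminus\Gamma_1$ we then
have $\abs m\le2C_0\wop{n_4^*}^{2s}n_5^*$. Both sets are invariant under permutations.

\textbf{(a)} \emph{The contribution of $\Gamma_2$.} We decompose all factors dyadically and
may assume $N_1\ge\dots\ge N_5$. Only terms with $N_1\simeq N_2\gtrsim K$ occur. For them
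the multiplier is $O(N_4^{2s}N_5)$. By Lemma \ref{lem:five}, the time integral of such a
term is bounded by a constant multiple of $(\rho+\rho^7)^5$ times
\[
N_1^{\frac12-2s+\eps}N_3^{-\frac16-s}N_4^{s-\frac16}N_5^{\frac56-s}
\le N_1^{\frac12-2s+\eps}N_3^{\frac12-s}\le N_1^{1-3s+\eps}.
\]
For $\eps<\kappa$ the dyadic sum is $O(K^{-\kappa}(\rho+\rho^7)^5)$.

\textbf{(b)} \emph{The contribution of $\Gamma_1$.} Let
$Q=\sum_{\Gamma_1}\frac m\Omega\prod_j\hat u(n_j)$. By the equation and symmetry,
\[
i\sum_{\Gamma_1}m\prod_{j=1}^5\hat u(n_j)=\frac{\mathrm dQ}{\mathrm dt}-5i\,\mathcal R,\qquad
\mathcal R:=\sum_{\Gamma_1}\frac m\Omega\,n_1\widehat{u^4}(n_1)\prod_{j=2}^5\hat u(n_j).
\]
Consider the parts of $Q$ and $\mathcal R$ with $N\le n_1^*<2N$, where $N\gtrsim K$. At
least one of $n_2,\dots,n_5$ has modulus at least $N/4$. We estimate that factor and the
first factor in $\ell^2$, and the other three in $\ell^1$. We have
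\[
\norm{\hat u}_{\ell^2(\abs n\ge N/4)}\lesssim N^{-s}\rho,\qquad
\norm{\hat u}_{\ell^1(\abs n<2N)}\lesssim N^{\frac12-s}\rho,\qquad
\norm{n\widehat{u^4}}_{\ell^2(\abs n<2N)}\lesssim N^{\frac52-4s}\rho^4,
\]
the last by \eqref{nl2}. As $\abs{m/\Omega}\lesssim N^{2s-2}$, the part of $Q$ is
$O(N^{-\frac12-2s}\rho^5)$ and the part of $\mathcal R$ is $O(N^{2-6s}\rho^8)$. Summing
over $N$ gives $\abs Q+\abs{\mathcal R}\lesssim K^{-\kappa}(\rho^5+\rho^8)$ at every time.
Integration over $[0,t]$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We have $\abs{\widehat{u^4}(n)}\lesssim\rho^4$. So the time derivative of the low frequency
part $\norm u_{H^s}^2-E_K(u)$ is $O(K^3\rho^5)$. Together with Proposition
\ref{prop:energy} this gives
\[
\rho^2\le\norm{u_0}_{H^s}^2+C\big(K^{-\kappa}(\rho^3+\rho^{33})+TK^3\rho^3\big)\rho^2.
\]
Choose first $K$ large and then $T\le1$ small, depending only on $s$ and $R$, so that the
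coefficient of $\rho^2$ on the right is at most $\frac14$ whenever $\rho\le2R$. The
inequality also holds on every shorter interval $[0,T']$. On each of them,
$\rho\le2\norm{u_0}_{H^s}$ implies $\rho\le\frac2{\sqrt3}\norm{u_0}_{H^s}$. The a priori
bound follows by continuity in $T'$.

For $u_0\in H^s$ with $\norm{u_0}_{H^s}\le R$, let $u^j$ be the smooth solution whose datum
is the $j$-th partial Fourier sum of $u_0$. On $[0,T]$ we have
$\norm{u^j(t)}_{H^s}\le2\norm{u_0}_{H^s}$ and
\[
E_K(u^j(t))\le E_K(u_0)+C_RK^{-\kappa}\quad\text{for all }K.
\]
The right-hand side tends to zero as $K\to\infty$, so all $u^j(t)$ lie in one compact
subset of $H^s$. Since $\partial_tu^j$ is bounded in $H^{-3}$, the sequence is
equicontinuous in $H^s$. A subsequence therefore converges in $C([0,T];H^s)$. The limit
solves \eqref{gkdv} in the sense of distributions because $H^s\subset L^4$.\qed

\appendix
\section{}
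The first two lemmas use the notation of Section \ref{sec3} and enter the proof of Lemma
\ref{lem:generic}.

\begin{lemma}[The resonant hypersurface]\label{lem:param}
There are an open ball $B\subset\BR^{k-1}$ and an embedding $\psi:B\to X$, given by
rational functions with rational coefficients, which maps the center of $B$ to $y^*$. Every
polynomial on $H$ of degree at most three which vanishes on $\cU:=\psi(B)$ is a constant
multiple of $\mathcal C(y)=\sum_i\sigma_iy_i^3$. In particular, $\cU$ spans $H$.
\end{lemma}

\begin{proof}
Near $y^*$ write $y_{1,2}=\frac12(\alpha^2\pm d)$ and $y_{3,4}=\frac12(\beta^2\pm d')$ with
$\alpha,\beta>0$. The equations of $X$ become
\[
y_5=\alpha^2-\beta^2-\sum_{i\ge6}y_i,\qquad
3(\alpha d+\beta d')(\alpha d-\beta d')=\beta^6-\alpha^6+4\sum_{i\ge5}y_i^3.
\]
At $y^*$ we have $d=0$ and $d'>0$, so $\zeta:=\alpha d+\beta d'\ne0$. Hence the $k-1$
parameters $\alpha,\beta,\zeta,y_6,\dots,y_q$ determine $y_5$, $d$ and $d'$ rationally.
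This defines $\psi$ on a small ball. It is an embedding because the parameters are smooth
functions of $y$.

The cubic $\mathcal C$ is irreducible on $H$. Otherwise the common zeros of two homogeneous
factors would form a set of dimension at least $k-2\ge2$ in the complexification of $H$,
on which the differential of $\mathcal C|_H$ vanishes. But this differential vanishes only
where $y_1^2=\dots=y_q^2$, which is a finite union of sets of dimension at most one. Two
coprime polynomials on the $k$-dimensional space $H$ cannot both vanish on a submanifold
of dimension $k-1$. So $\mathcal C$ divides every polynomial which vanishes on $\cU$.
\end{proof}

\begin{lemma}[Short linear relations]\label{lem:tensor}
Let $c:\{1,\dots,q\}^L\to\BR$ be nonzero with at most $q$ nonzero entries. If
$\Lambda_c=\sum_wc_wn_w$ vanishes on $H^L$, then $c$ is a multiple of $\sigma^F$ for a
line $F$.
\end{lemma}

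\begin{proof}
For $L=1$ this is the definition of $H$. For $L\ge2$ we argue by induction. With
$c^i=c(\,\cdot\,,i)$ we have $\Lambda_c=\sum_i\Lambda_{c^i}\,y_i^L$. This vanishes for all
$y^L\in H$, so $\Lambda_{c^i}=\sigma_i\Lambda$ for a single multilinear form $\Lambda$ on
$H^{L-1}$.

If $\Lambda=0$, every nonzero $c^i$ has the asserted form and thus has $q$ nonzero entries.
Then only one $c^i$ is nonzero, and the claim follows.

If $\Lambda\ne0$, all $c^i$ are nonzero. So each has exactly one nonzero entry, say at
$w^i$, and the monomials $n_{w^i}$ are proportional on $H^{L-1}$. No two coordinates are
proportional on $H$. By unique factorization $w^1=\dots=w^q$. Thus $c$ is supported on a
line, and $\Lambda_{c^i}=\sigma_i\Lambda$ shows that it is proportional to $\sigma$ there.
\end{proof}

The last lemma is used in Proposition \ref{prop:energy}. Its first step is a double mean
value estimate of the kind used in \cite{CKSTT03}.

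\begin{lemma}[Symbol bound]\label{lem:symbol}
Let $0<s<\frac12$. Let $f$ be smooth and odd with
$\abs{f^{(j)}(\xi)}\lesssim\wop\xi^{2s+1-j}$ for $j=1,2,3$. If $n_1+\dots+n_5=0$ and
$\abs{n_1}\ge\dots\ge\abs{n_5}$, then
\[
\Big|\sum_if(n_i)\Big|\lesssim\wop{n_1}^{2s-2}\Big|\sum_in_i^3\Big|+\wop{n_4}^{2s}\abs{n_5}.
\]
\end{lemma}

\begin{proof}
We first show that for $\xi_1+\dots+\xi_4=0$,
\begin{equation}\label{four}
\Big|\sum_if(\xi_i)\Big|\lesssim\wop{\max_i\abs{\xi_i}}^{2s-2}\Big|\sum_i\xi_i^3\Big|.
\end{equation}
Let $p_1,p_2,p_3$ be the numbers $\xi_1+\xi_2$, $\xi_1+\xi_3$, $\xi_1+\xi_4$, ordered so
that $\abs{p_1}\le\abs{p_2}\le\abs{p_3}$. The $\xi_i$ are the sums
$\frac12(\pm p_1\pm p_2\pm p_3)$ with an even number of minus signs. Hence
$\abs{p_3}\simeq\max_i\abs{\xi_i}$ and, as $f$ is odd,
\[
\sum_if(\xi_i)=\frac12\int_{-p_1/2}^{p_1/2}\int_{-p_2/2}^{p_2/2}\int_{-p_3/2}^{p_3/2}
f'''(t_1+t_2+t_3)\di t_3\di t_2\di t_1.
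\]
The same formula gives $\sum_i\xi_i^3=3p_1p_2p_3$. This proves \eqref{four} if
$\abs{p_3}\le1$.

Otherwise we carry out the integration in $t_3$ and are left with the integrands
$f''(t_1+t_2\pm p_3/2)$. If $\abs{p_2}\le\abs{p_3}/4$, they are $O(\abs{p_3}^{2s-1})$. If
$\abs{p_2}>\abs{p_3}/4$, their integrals in $t_2$ are
$O(\abs{p_3}^{2s})=O(\abs{p_2}\abs{p_3}^{2s-1})$. In both cases the total is
$O(\abs{p_1p_2}\abs{p_3}^{2s-1})$, and \eqref{four} follows.

Now apply \eqref{four} to $(n_1,n_2,n_3,n_4+n_5)$. Merging $n_4$ and $n_5$ changes
$\sum_if(n_i)$ by $O(\wop{n_4}^{2s}\abs{n_5})$ and $\sum_in_i^3$ by $O(n_4^2\abs{n_5})$.
Since $\wop{n_1}^{2s-2}n_4^2\le\wop{n_4}^{2s}$, the claim follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BW} J. Bao and Y. Wu, \emph{Global well-posedness for periodic generalized
Korteweg--de Vries equation}, Indiana Univ. Math. J. 66 (2017).

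\bibitem{BT} I. Bejenaru and T. Tao, \emph{Sharp well-posedness and ill-posedness results
for a quadratic non-linear Schr\"odinger equation}, J. Funct. Anal. 233 (2006).

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice
subsets and applications to nonlinear evolution equations II}, Geom. Funct. Anal. 3 (1993).

\bibitem{B96} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth
solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996).

\bibitem{B00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal.,
Special Volume (2000).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling
conjecture}, Ann. of Math. 182 (2015).

\bibitem{Ca} R. Carles, \emph{Norm inflation and loss of regularity in negative Sobolev
spaces for KdV and KP}, arXiv:2605.23698.

\bibitem{CK} R. Carles and T. Kappeler, \emph{Norm-inflation for periodic NLS equations in
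negative Sobolev spaces}, arXiv:1507.04218.

\bibitem{ChK} A. Chapouto and N. Kishimoto, \emph{Invariance of the Gibbs measures for
periodic generalized Korteweg--de Vries equations}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Asymptotics, frequency modulation,
and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. 125
(2003).

\bibitem{CKSTT03} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Sharp
global well-posedness for KdV and modified KdV on $\BR$ and $\BT$}, J. Amer. Math. Soc. 16
(2003).

\bibitem{CKSTT04} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Multilinear estimates for periodic KdV equations, and applications}, J. Funct. Anal.
211 (2004); arXiv:math/0110049.

\bibitem{CKSTT10} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear
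Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel
operators}, Ast\'erisque 389 (2017).

\bibitem{Gr} F. Grube, \emph{Norm inflation for the Zakharov system}, arXiv preprint,
March 2022.

\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero and M. Procesi, \emph{Strong
nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for
the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023).

\bibitem{IO} T. Iwabuchi and T. Ogawa, \emph{Ill-posedness for the nonlinear Schr\"odinger
equation with quadratic non-linearity in low dimensions}, Trans. Amer. Math. Soc. 367
(2015).

\bibitem{KT1} T. Kappeler and P. Topalov, \emph{Global wellposedness of KdV in
$H^{-1}(\BT,\BR)$}, Duke Math. J. 135 (2006).

\bibitem{KT2} T. Kappeler and P. Topalov, \emph{Global well-posedness of mKdV in
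$L^2(\BT,\BR)$}, Comm. Partial Differential Equations 30 (2005).

\bibitem{Ki} N. Kishimoto, \emph{A remark on norm inflation for nonlinear Schr\"odinger
equations}, Commun. Pure Appl. Anal. 18 (2019).

\bibitem{KoT} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the
Benjamin--Ono equation in $H^s(\BR)$}, Int. Math. Res. Not. (2003).

\bibitem{MM} A. Maspero and F. Murgante, \emph{One dimensional energy cascades in a
fractional quasilinear NLS}, arXiv preprint, 2024.

\bibitem{Mo} L. Molinet, \emph{Sharp ill-posedness results for the KdV and mKdV equations
on the torus}, Adv. Math. 230 (2012).

\bibitem{Sc} R. Schippa, \emph{On the existence of periodic solutions to the modified
Korteweg--de Vries equation below $H^{1/2}(\BT)$}, J. Evol. Equ. 20 (2020).

\bibitem{Sch} S. Schochet, \emph{Fast singular limits of hyperbolic PDEs}, J. Differential
Equations 114 (1994).

\bibitem{St1} G. Staffilani, \emph{On solutions for periodic generalized KdV equations},
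Int. Math. Res. Not. (1997).
\end{thebibliography}

\end{document}
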